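\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bV}{\mathbb V}
\newcommand{\bM}{\mathbb M}
\newcommand{\bE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\tS}{\widetilde S}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
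\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the critical locus of the Hodge norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the flat directions of the Hodge norm of a real class in an arbitrary polarized variation of Hodge structure over an algebraic variety. Each connected component of the critical locus maps into one orbit of the stabilizer of the class, and the image of the class under the Weil operator is constant on it. Thus the mechanism found by Ferrara and Marrani in symmetric models accounts for all moduli of attractors and flux vacua on Calabi--Yau moduli spaces. We also show that the critical locus of an archimedean height pairing of a normal function with itself is algebraic.
\end{abstract}
\maketitle

\section{Introduction}

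Let $\mathcal X\to S$ be a smooth projective family of Calabi--Yau threefolds with $b_1=0$ over a smooth quasi-projective variety, with everywhere injective Kodaira--Spencer map. Over the universal cover $\tS$, identify the groups $H^3(X_s,\R)$ with a fixed symplectic space $V_\R$. A class $v\in V_\R$ has a Hodge norm
\[\|v\|_s^2=\int_{X_s}v\wedge *_s v,\]
which is a real-analytic function of $s$. This is the black hole potential with charge $v$ of Ferrara, Gibbons and Kallosh \cite{FGK}. We call all its critical points \emph{attractors}. The supersymmetric attractors, where $v^{2,1}=0$, are nondegenerate minima. The others can be degenerate, and can move in families known as \emph{flat directions}.

The problem is to understand which degenerate directions are actually flat. In the cubic approximation, Tripathy and Trivedi \cite{TT} found $h^{2,1}-1$ null directions of the Hessian. Higher order terms and corrections were then studied in particular models \cite{NTT,BFMS}. When $\tS$ is a symmetric domain, Ferrara and Marrani \cite{FM} showed that the flat directions are orbits of the stabilizer of the charge. In general no Lie group of positive dimension acts on $\tS$, so one might expect flat directions of other kinds. We show in \S\ref{S41} that there are none.

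\begin{theorem}\label{thm-cy}
Let $v\neq0$, and let $Z\subset\tS$ be a connected component of the set of attractors with charge $v$. The Hodge structures parametrized by $Z$ lie in one orbit of the stabilizer of $v$ in $\mathrm{Sp}(V_\R)$. The class $*_sv$ and the norms $\|v^{3,0}\|$ and $\|v^{2,1}\|$ are constant on $Z$. Moreover:
\begin{enumerate}
\item[(i)] if $v^{3,0}=0$ on $Z$, then $Z$ is complex analytic, of complex dimension at most $h^{2,1}-1$;
\item[(ii)] if $v^{3,0}\neq0$ on $Z$, then $Z$ is totally real at its smooth points, of real dimension at most $h^{2,1}-1$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the monodromy, the charge need not be generic, and $Z$ may lie inside any special subvariety. The first two assertions hold in every weight, as the next theorem shows. A more precise form is given in Theorem \ref{main}.

\begin{theorem}\label{main-intro}
Let $(\bV,Q)$ be a polarized $\Z$-variation of Hodge structure on a smooth quasi-projective variety $S$, with Weil operator $C_s$, and let $v\in V_\R$. Let $Z$ be a connected component of the critical locus of $s\mapsto\|v\|_s^2$ on $\tS$. Then $C_sv$ is constant on $Z$. For all $s,s'\in Z$, some element of $\Aut(V_\R,Q)$ fixes $v$ and carries the Hodge structure at $s$ to the one at $s'$.
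\end{theorem}

The closest results in Hodge theory that we know of concern absolute minima in even weight. Cattani, Deligne and Kaplan \cite{CDK} treat integral Hodge classes. Bakker, Grimm, Schnell and Tsimerman \cite{BGST} treat integral self-dual classes, for which $C_sv=v$ by definition. Theorem \ref{main-intro} shows that an equation $C_sv=v'$, with $v'$ constant, holds on every critical component, including those made of saddle points.

\begin{remark}\label{rem-scope}
The theorem fails over non-algebraic bases, so it is not a consequence of Griffiths transversality alone. On the strip $0<\im t<2$, take the product of the elliptic curves with periods $t$ and $2i-t$. The sum $v$ of the two cycles of period $1$ has squared norm $1/y+1/(2-y)$, where $y=\im t$. The line $y=1$ is critical, and $C_tv$ varies along it.

The theorem does not say that $Z$ fills the orbit, which need not be horizontal. Nor does it bound the number of components.
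\end{remark}

For mixed variations the same method gives an algebraicity statement, parallel to the theorem of Brosnan and Pearlstein \cite{BP} on zero loci of normal functions. The terms are defined in \S\ref{S32}.

\begin{theorem}\label{height-intro}
Let $\hgt\colon S\to\R$ be the archimedean height of a symmetric biextension with normal function $\nu$. The critical locus of $\hgt$ is a closed complex algebraic subset of $S$, and the Betti map of $\nu$ is locally constant on it.
\end{theorem}

For example, the Arakelov Green function with any given pole on any compact Riemann surface of positive genus has finitely many critical points (\S\ref{S43}).

\subsection{Ideas of the proofs}
The critical locus is cut out by as many equations as there are variables, so an arc of critical points is an atypical intersection. To make the equations holomorphic we work on $S\times\overline S$, a device used for real unlikely intersections by Tamiozzo \cite{Tam}. An infinitesimal form of the Ax--Schanuel theorem \cite{Ax,BT,BCFN} then shows that the function is also critical along the whole monodromy orbit of the Zariski closure of the arc. For the Hodge norm, we conclude with the convexity argument of Kempf and Ness \cite{KN}. For the height, we use a commutator in the Heisenberg group.

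\section{Preliminaries on monodromy and flat frames}

Base varieties are smooth, connected and quasi-projective over $\C$. Variations have an integral structure, and are polarizable if pure, or graded-polarizable and admissible if mixed. Their flat bundles and Hodge subbundles are algebraic \cite{Sch,Kas}. An \emph{arc} is a real-analytic map from an open interval. The Zariski closure of an arc is irreducible, and does not change when the interval is shrunk.

\subsection{Velocities of a variation}
Let $(\bV,Q)$ be pure of weight $w$. For $s\in\tS$, let $\pi_s^{p,q}\in\End(V_\C)$ be the Hodge projectors and $C_s=\sum i^{p-q}\pi_s^{p,q}$ the Weil operator. The Hodge inner product is $\langle u,u'\rangle_s=Q(C_su,\overline{u'})$.

For a tangent vector $\xi$ at $s$, let $\theta_\xi$ be the Higgs field, an endomorphism of type $(-1,1)$. We call
\[Y_\xi=\theta_\xi+\overline{\theta_\xi}\]
the \emph{velocity} of the variation along $\xi$. It is a real infinitesimal isometry of $Q$, and it anticommutes with $C_s$. Griffiths transversality gives, for the real directional derivative $\partial_\xi$,
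\begin{equation}\label{eq-vel}
\partial_\xi\pi^{p,q}=[Y_\xi,\pi^{p,q}],\qquad \partial_\xi C=[Y_\xi,C]=-2CY_\xi .
\end{equation}
The adjoint of a real infinitesimal isometry $X$ is $-CXC^{-1}$. If two such operators $X,X'$ anticommute with $C$, they are therefore self-adjoint. Since $[X',[X,C]]=2C(X'X+XX')$, we get for $v\in V_\R$
\begin{equation}\label{eq-convex}
Q([X,C]v,v)=-2\langle Xv,v\rangle,\qquad Q([X',[X,C]]v,v)=4\langle Xv,X'v\rangle .
\end{equation}

The \emph{monodromy algebra} of a local system is the complex Lie algebra of the Zariski closure of its monodromy group. The following facts are standard.

\begin{lemma}\label{lem-mono}
The monodromy algebra $\fg$ of a pure variation is semisimple. At every point it is normalized by the Weil operator and contains all velocities.
\end{lemma}
\begin{proof}
For semisimplicity see \cite[\S4.2]{Del2} and \cite[\S7]{Sch}. Apply the theorem of the fixed part \cite[(7.22)]{Sch} on a finite \'etale cover. It shows that the $\fg$-invariants in each tensor space form a sub-Hodge structure with constant Hodge decomposition. Let $u$ be an invariant of type $(p,q)$. Differentiating $\pi^{p,q}u=u$ gives $Y_\xi u=\pi^{p,q}Y_\xi u=0$. As $\fg$ is semisimple, it is the annihilator of its tensor invariants. Both assertions follow.
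\end{proof}

\subsection{Flat frames along a Zariski dense arc}
Let $(\mathcal U,\nabla)$ be an algebraic flat bundle on $B$, and let $c$ be a Zariski dense arc in $B$. Identify the fibers along $c$ with one vector space $U$ by parallel transport. Let $\fg\subset\End(U)$ be the monodromy algebra.

Let $P\to B$ be the bundle of isomorphisms $\psi\colon\mathcal U_x\to U$, on which $\GL(U)$ acts from the left. The connection defines an algebraic $\End(U)$-valued form $\Theta$ on $P$, whose kernel is the horizontal distribution. If $\tau$ is a local flat trivialization and $\psi=\gamma\circ\tau_x$, then $\Theta=d\gamma\,\gamma^{-1}$. Our identification of the fibers is a horizontal lift $\hat c$ of $c$. Let $W\subset P$ be the Zariski closure of $\hat c$.

The next statement is the form of Ax--Schanuel that we need. Its proof follows Ax \cite{Ax} and Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

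\begin{proposition}\label{prop-ax}
There is a dense Zariski open subset $W^\circ$ of the smooth locus of $W$ such that $\Theta(T_yW)\supset[\fg,\fg]$ for all $y\in W^\circ$.
\end{proposition}
\begin{proof}
Let $W^\circ$ be the set of smooth points where $\Theta|_{TW}$ has maximal rank, and put $\fh_y=\Theta(T_yW)$. The map $y\mapsto\fh_y$ is a morphism from $W^\circ$ to a Grassmannian. Locally, $\gamma|_{W^\circ}$ has constant rank, so it is a submersion onto a submanifold $N\subset\GL(U)$. Then $\fh_y=(T_{\gamma(y)}N)\gamma(y)^{-1}$ depends only on $\gamma(y)$, and is constant on a subarc of $\hat c$. This subarc is Zariski dense, so $\fh_y=\fh$ is constant on $W^\circ$. The right-invariant vector fields defined by $\fh$ span $TN$. Hence $\fh$ is a Lie subalgebra.

Let $H$ be the smallest algebraic subgroup of $\GL(U)$ with $\fh\subset\Lie H$. The algebraic fiber bundle $H\backslash P\to B$ inherits a flat connection. Let $W'$ be the closure of the image of $W$ in it. Since $\Theta(TW^\circ)\subset\Lie H$, the variety $W'$ is generically horizontal. It also dominates $B$. It is therefore finite \'etale and horizontal over a dense open subset $B'\subset B$.

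The fiber of $W'$ over a point $c(t)\in B'$ is a finite subset of $H\backslash\GL(U)$. It contains the trivial coset and is stable under monodromy. Since $\pi_1(B')\to\pi_1(B)$ is onto, $H$ contains a subgroup of finite index of the monodromy group. Thus $\fg\subset\Lie H$. Finally, $[\Lie H,\Lie H]=[\fh,\fh]\subset\fh$ by Chevalley's theorem \cite[Corollary 7.9]{Bor}.
\end{proof}

\subsection{Critical arcs}\label{S23}
A closed real-analytic set is locally connected, and it is the image of a real-analytic manifold under a proper analytic map \cite{BM}. Any two points in one of its connected components are therefore joined by a finite chain of arcs in the set. So it is enough to study arcs of critical points.

Let $\bM$ be a pure or mixed variation on $S$, with fiber $M$ and Hodge filtration $F_s$. Let $\overline S$ be the conjugate variety, which has the same underlying manifold as $S$. It carries a variation $\overline\bM$ with the same local system and weight filtration, and with Hodge filtration $\overline{F_s}$. If $\bM$ is pure of weight $w$ and polarized by $Q$, then $\overline\bM$ has Weil operator $(-1)^wC_s$ and is polarized by $(-1)^wQ$.

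Let $\delta\colon\tS\to S\times\overline S$ be the covering map followed by the diagonal. Given an arc $c$ in $\tS$, let $B$ be the smooth locus of the Zariski closure of $\delta\circ c$. We shrink the interval so that $\delta\circ c$ lies in $B$.

\begin{definition}
The \emph{monodromy algebra of $c$} is the monodromy algebra
\[\fg\subset\End(M_\C)\oplus\End(M_\C)\]
of the restriction of $\mathrm{pr}_1^*\bM\oplus\mathrm{pr}_2^*\overline\bM$ to $B$. The \emph{real hull} $R$ of $c$ is the connected component of $\delta^{-1}(B)$ containing $c$.
\end{definition}

Exchanging the two factors defines an antiholomorphic involution of $B$, and $R$ covers a component of its fixed locus. Hence $R$ is a real-analytic manifold and $T_{\delta(s)}B=T_sR\otimes_\R\C$. Locally, $R$ is the real Zariski closure of the arc.

\begin{proposition}\label{prop-crit}
Let $e(F,F')$ be a rational function of two flags in $M_\C$, regular at all the points $(F_s,\overline{F_s})$. Suppose that $c$ consists of critical points of $s\mapsto e(F_s,\overline{F_s})$. Then for every point $s$ of $c$ and every $(X,X')\in[\fg,\fg]$,
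\[\frac{d}{d\epsilon}\Big|_{\epsilon=0}e\big(\exp(\epsilon X)F_s,\ \exp(\epsilon X')\overline{F_s}\big)=0 .\]
\end{proposition}
\begin{proof}
The function $e(F_s,\overline{F_{s'}})$ is holomorphic near the diagonal of $\tS\times\overline{\tS}$. The real tangent space of the diagonal spans the ambient tangent space over $\C$. Hence the differential of this function vanishes at each point $(c(t),c(t))$.

Form $P$, $\hat c$ and $W$ for the flat bundle of $\mathrm{pr}_1^*\bM\oplus\mathrm{pr}_2^*\overline\bM$ on $B$ and the arc $\delta\circ c$. For $x\in B$, write $\mathcal F_x$ and $\mathcal F'_x$ for the Hodge flags of the two summands. Write $\psi_{11},\psi_{22}$ for the diagonal blocks of a frame $\psi$. Then
\[f(x,\psi)=e(\psi_{11}\mathcal F_x,\psi_{22}\mathcal F'_x)\]
is a rational function on $P$, regular along $\hat c$. By the first paragraph, $df$ kills the horizontal vectors at every point of $\hat c$. In particular $f$ is constant on $\hat c$, and hence on $W$.

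Let $y=\hat c(t)$ lie in $W^\circ$. By Proposition \ref{prop-ax}, some $\eta\in T_yW$ has $\Theta(\eta)=(X,X')$. The form $df$ kills both $\eta$ and its horizontal part. It therefore kills the vertical part $(X,X')\cdot y$, which is the assertion at $c(t)$. This applies to all $t$ outside a discrete set, and the remaining values follow by continuity.
\end{proof}

\section{Critical loci of Hodge norms and heights}

\subsection{The main theorem}
Let $(\bV,Q)$ be a pure variation on $S$. Let $c$ be an arc in $\tS$, shrunk as in \S\ref{S23}, with monodromy algebra $\fg$ and real hull $R$. Put
\[\fl=\{X\in\End(V_\R):(X,X)\in\fg\}.\]
Let $L\subset\Aut(V_\R,Q)$ be the corresponding connected Lie group, which is the identity component of a real algebraic group. For $s\in R$, let $\fp_s$ be the space of elements of $\fl$ that anticommute with $C_s$.

\begin{theorem}\label{main}
The Hodge structures parametrized by $R$ lie in one orbit of $L$. Suppose that $v\in V_\R$ and that $c$ consists of critical points of $s\mapsto\|v\|_s^2$. Then:
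\begin{enumerate}
\item[(i)] at each point $s$ of $c$, the vector $v$ has minimal norm in its orbit $Lv$; consequently $\|v\|_s\leq\|v\|_{s'}$ for all $s'\in R$;
\item[(ii)] $Y_{\dot c(t)}v=0$ for all $t$;
\item[(iii)] for $t$ outside a discrete set and $s=c(t)$, the map $\xi\mapsto Y_\xi v$ sends $T_sR$ onto $\fp_sv$.
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that the weight is even and that $L$ is the identity component of the full orthogonal group. Then the minimal vectors in (i) are those with $C_sv=\pm v$. In general, (i) is the analogue of self-duality for the smaller group $L$. By (ii) and (iii), a nonconstant critical arc satisfies $\dim R>\dim\fp_sv$ at its general point.
\end{remark}

\begin{proof}
For $\xi\in T_sR$, the variation $\mathrm{pr}_1^*\bV\oplus\mathrm{pr}_2^*\overline\bV$ on $B$ has velocity $(Y_\xi,Y_\xi)$ and Weil operator $(C_s,\pm C_s)$. By Lemma \ref{lem-mono}, we have $Y_\xi\in\fp_s$, and $C_s$ normalizes $\fl$. Along a smooth path $a(t)$ in $R$, solve
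\begin{equation}\label{eq-ode}
\dot\gamma(t)=Y_{\dot a(t)}\gamma(t),\qquad\gamma(t_0)=1 .
\end{equation}
Then $\gamma(t)\in L$. By \eqref{eq-vel}, $\gamma(t)$ carries the Hodge structure at $a(t_0)$ to the one at $a(t)$. This proves the first sentence.

For $w$-opposed flags $F,F'$, let $C(F,F')$ act by $i^{p-q}$ on $F^p\cap F'^q$, where $p+q=w$. The function $e(F,F')=Q(C(F,F')v,v)$ is regular on the Zariski open set of such pairs, and $e(F_s,\overline{F_s})=\|v\|_s^2$. Since $\fg$ is semisimple, Proposition \ref{prop-crit} applies to $(X,X)$ for every $X\in\fl$. It gives
\begin{equation}\label{eq-moment}
Q([X,C_{c(t)}]v,v)=0\qquad\text{for all $X\in\fl$ and all $t$.}
\end{equation}

(i) The group $L$ is stable under taking adjoints for $\langle\,,\rangle_s$. Hence $L=K\exp(\fp_s)$, where $K$ acts by isometries \cite{Mos}. Each $X\in\fp_s$ is self-adjoint, so $\epsilon\mapsto\|\exp(\epsilon X)v\|_s^2$ is convex. Its derivative at $0$ vanishes by \eqref{eq-convex} and \eqref{eq-moment}. Thus $v$ has minimal norm in $Lv$. If $\gamma\in L$ carries the Hodge structure at $s$ to the one at $s'$, then $\|v\|_{s'}=\|\gamma^{-1}v\|_s\geq\|v\|_s$.

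(ii) Fix $t_0$. In \eqref{eq-moment}, take for $X$ the fixed element $Y=Y_{\dot c(t_0)}$ of $\fl$, and differentiate with respect to $t$ at $t_0$. By \eqref{eq-vel} and \eqref{eq-convex},
\[0=Q([Y,[Y,C_{c(t_0)}]]v,v)=4\|Yv\|_{c(t_0)}^2 .\]

(iii) We use the notation of the proof of Proposition \ref{prop-crit}. Choose $t$ with $y=\hat c(t)\in W^\circ$. For $X'\in\fp_s$, let $m_{X'}$ be the derivative of $f$ along the vertical vector field defined by $(X',X')$. This rational function vanishes on $\hat c$ by \eqref{eq-moment}, so it vanishes on $W$.

Given $X\in\fp_s$, choose $\eta\in T_yW$ with $\Theta(\eta)=(X,X)$. Write its image in $TB$ as $\xi_1+i\xi_2$, with $\xi_1,\xi_2\in T_sR$. By \eqref{eq-vel} and \eqref{eq-convex},
\[0=dm_{X'}(\eta)=4\langle Xv+Y_{\xi_1}v,X'v\rangle_s+4i\langle Y_{\xi_2}v,X'v\rangle_s .\]
Take real parts and put $X'=X+Y_{\xi_1}$. This gives $Xv=-Y_{\xi_1}v$, as required.
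\end{proof}

\begin{proof}[Proof of Theorem \ref{main-intro}]
It suffices to treat two points on one arc $c$ in $Z$. By Theorem \ref{main}(ii), $Y_{\dot c(t)}v=0$ on a subinterval, and hence for all $t$ by analyticity. Equation \eqref{eq-vel} shows that $C_{c(t)}v$ is constant. Let $\gamma(t)\in\Aut(V_\R,Q)$ solve \eqref{eq-ode} along $c$. Both $\gamma(t)v$ and the constant function $v$ solve $\dot u=Y_{\dot c}u$ with $u(t_0)=v$. So $\gamma(t)$ fixes $v$, and it transports the Hodge structures as before.
\end{proof}

We deduce a test for isolatedness that involves only the first derivative of the period map. It applies however degenerate the Hessian is.

\begin{corollary}\label{cor-isolated}
Let $s$ be a critical point of the Hodge norm of $v$. If $Y_\xi v\neq0$ for every nonzero $\xi\in T_s\tS$, then $s$ is an isolated critical point.
\end{corollary}
\begin{proof}
The hypothesis is open in $s$. By Theorem \ref{main}(ii), every critical arc through $s$ is constant. The component of $s$ is thus a point, and the critical locus is locally connected.
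\end{proof}

\subsection{Algebraicity for height pairings}\label{S32}
We follow Hain's description of archimedean heights by biextensions \cite{Hain}.

\begin{definition}
A \emph{symmetric biextension} on $S$ consists of a mixed variation $\bM$ whose only nonzero graded pieces are
\[\Gr^W_0=\Z(0),\qquad\Gr^W_{-1}=\bV,\qquad\Gr^W_{-2}=\Z(1),\]
together with a perfect pairing of rational variations
\[\{\,,\}\colon(\bM/W_{-2})\otimes W_{-1}\longrightarrow\Q(1)\]
that induces a polarization $Q$ of $\bV$. Its \emph{normal function} $\nu$ is the class of the extension $\bE=\bM/W_{-2}$.
\end{definition}

Let $z$ generate the lattice $W_{-2}$. For $s\in\tS$, there is a unique real lift $\beta(s)\in F^0E_s$ of $1\in\Z(0)$. The map $\beta$ is the \emph{Betti map}. Let $e_s\in F^0M_s$ be the unique lift of $\beta(s)$. The \emph{height} is defined by
\[e_s-\overline{e_s}=2i\hgt(s)\,z .\]
It descends to a real-analytic function on $S$.

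\begin{proof}[Proof of Theorem \ref{height-intro}]
\emph{Step 1: $\beta$ is constant on every critical arc $c$.}
For subspaces $F,F'\subset M_\C$ of the same dimension as $F^0M_s$, consider the square linear system
\[u\in F,\qquad u'\in F',\qquad u\equiv1\bmod W_{-1},\qquad u-u'=2i\,e\,z\]
in the unknowns $u,u'$ and $e\in\C$. At $(F^0M_s,\overline{F^0M_s})$ it has a unique solution, with $e=\hgt(s)$. It therefore defines a rational function $e(F,F')$ to which Proposition \ref{prop-crit} applies. Let $\zeta\in\End(M)$ kill $W_{-1}$ and send each lift of $1$ to $z$. Then
\begin{equation}\label{eq-center}
e\big(\exp(\lambda\zeta)F,\exp(\lambda'\zeta)F'\big)=e(F,F')+\frac{\lambda-\lambda'}{2i}.
\end{equation}

Let $\fg$ be the monodromy algebra of $c$, and $\fn\subset\fg$ the ideal acting trivially on the graded pieces. An element $X=(X_1,X_2)$ of $\fn$ determines $a=(a_1,a_2)\in V_\C\oplus V_\C$, where $a_j$ is the image under $X_j$ of a lift of $1$, taken modulo $W_{-2}$. Let $\fu$ be the space of these vectors $a$.

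Put $\kappa=\{\beta(s),z\}$, a nonzero constant. Since $X_j$ preserves the pairing, $X_jb=-\kappa^{-1}Q(a_j,b)z$ for $b\in W_{-1}$. Hence, for $X,X'\in\fn$,
\[[X,X']=-2\kappa^{-1}\big(Q(a_1,a_1')\zeta,\ Q(a_2,a_2')\zeta\big).\]
Proposition \ref{prop-crit} and \eqref{eq-center} give $Q(a_1,a_1')-Q(a_2,a_2')=0$. So $\fu$ is isotropic for $Q\oplus(-Q)$.

This form polarizes $\mathrm{pr}_1^*\bV\oplus\mathrm{pr}_2^*\overline\bV$. By Andr\'e's theorem \cite[Theorem 1]{And}, the Mumford--Tate group at a Hodge generic point of $B$ normalizes $\fg$. At such a point $\fu$ is a sub-Hodge structure, so the polarization is nondegenerate on it. Therefore $\fu=0$.

The monodromy algebra of $\mathrm{pr}_1^*\bE\oplus\mathrm{pr}_2^*\overline\bE$ on $B$ thus maps isomorphically to that of its graded variation, and is semisimple. As in \cite[\S2.2]{KT}, the extension of local systems $\mathrm{pr}_1^*\bE_\Q$ then splits on a finite \'etale cover of $B$. By the theorem of the fixed part \cite[(4.19)]{SZ}, its invariants form a constant mixed Hodge substructure, which surjects onto $\Q(0)$. The real lift of $1$ in $F^0$ of this substructure is flat, and it equals $\beta$ by uniqueness. This proves Step 1. It follows that $\beta$ is locally constant on the critical locus.

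\emph{Step 2: the critical locus is complex analytic.}
Work near a critical point $s_0$. The set
\[T=\{s:\beta(s)=\beta(s_0)\}=\{s:\beta(s_0)\in F^0E_s\}\]
is complex analytic, and it contains the nearby critical points by Step 1. Choose a real lift $e_0\in M_\R$ of $\beta(s_0)$. Let $\ell$ be the real linear form on $M$ with $\ell(e_0)=0$ and $\ell(b)=\kappa^{-1}\{\beta(s_0),b\}$ for $b\in W_{-1}$. Then $\ell(z)=1$, so $\hgt(s)=\im\ell(e_s)$. For $s\in T$, the form $\ell$ vanishes on $F^0_sW_{-1}$, because $F^0\C(1)=0$.

The space $J=\overline{F^0_{s_0}W_{-1}}\oplus\C z$ is a complement of $F^0M_s$ for $s$ near $s_0$. So there is a unique vector $\tilde e_s\in F^0M_s\cap(e_0+J)$. It is holomorphic in $s$, and it equals $e_s$ on $T$. Write
\[e_s-\tilde e_s=\sum_j\alpha_j(s)b_j(s),\]
where $(b_j)$ is a holomorphic frame of $F^0W_{-1}$ and the $\alpha_j$ are real-analytic. Both $\alpha_j$ and $\ell(b_j)$ vanish on $T$. Hence $\hgt$ and $\im\ell(\tilde e)$ have the same differential on $T_s\tS$ at each $s\in T$. Near $s_0$, the critical locus is therefore the intersection of $T$ with the zero set of the holomorphic form $d\ell(\tilde e)$.

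\emph{Step 3: algebraicity.}
There is a finite cover of $S$ by simply connected definable open sets on which the lifted period map is definable in $\R_{\mathrm{an},\exp}$ \cite{BBKT}. Since $e$ is rational, the function $\hgt$ and its critical locus are definable. A closed complex analytic definable subset of an algebraic variety is algebraic, by the theorem of Peterzil and Starchenko \cite{PS}.
\end{proof}

\section{Applications}

\subsection{Attractors on Calabi--Yau threefolds}\label{S41}
\begin{proof}[Proof of Theorem \ref{thm-cy}]
Up to sign, $*_s$ is the Weil operator on $H^3$. The assertions on the orbit, on $*_sv$ and on the norms of the Hodge components therefore follow from Theorem \ref{main-intro}.

Let $\xi$ be tangent to $Z$ at a smooth point. Theorem \ref{main}(ii) gives $Y_\xi v=0$. The components of type $(3,0)$ and $(2,1)$ of this equation are
\begin{equation}\label{eq-cy}
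\overline{\theta_\xi}\,v^{2,1}=0,\qquad\theta_\xi v^{3,0}+\overline{\theta_\xi}\,v^{1,2}=0 .
\end{equation}
If $\Omega$ generates $V^{3,0}$, the map $\xi\mapsto\theta_\xi\Omega$ embeds $T_s\tS$ in $V^{2,1}$, by the assumption on the Kodaira--Spencer map. If $v^{2,1}=0$, the second equation gives $\xi=0$, so $Z$ is a point. Assume now that $v^{2,1}\neq0$. The operator $\overline{\theta_\xi}$ is the adjoint of $\theta_\xi$. The first equation thus places $\theta_\xi\Omega$ in the hyperplane orthogonal to $v^{2,1}$, which has complex dimension $h^{2,1}-1$.

Suppose that $v^{3,0}\neq0$. If $\xi$ and $i\xi$ both satisfy the second equation of \eqref{eq-cy}, then $\theta_\xi v^{3,0}=0$ and $\xi=0$. The tangent space of $Z$ is thus a totally real subspace of that hyperplane. This proves (ii).

Suppose that $v^{3,0}=0$ on $Z$. Then $u=v^{2,1}=\frac12(v-iC_sv)$ is constant on $Z$. The locus where $u$ has type $(2,1)$ is given by the holomorphic conditions $u\in F^2_s$ and $\overline u\in F^1_s$. On this locus, \eqref{eq-vel} shows that the derivative of $\|v\|^2$ along $\xi$ is a fixed nonzero multiple of $\im Q(\theta_\xi u,u)$. Criticality is therefore equivalent to the holomorphic condition that $Q(\theta_\xi u,u)=0$ for all $\xi$. So $Z$ is complex analytic, and (i) follows.
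\end{proof}

In particular, all attractors are isolated when $h^{2,1}=1$, as for the mirror quintic.

\subsection{Flux potentials on Calabi--Yau fourfolds}
Let $\bV$ be the primitive fourth cohomology of a smooth projective family of Calabi--Yau fourfolds over $S$, with everywhere injective Kodaira--Spencer map. Up to a constant factor, the potential of a flux $v\in V_\R$ is $\|v\|_s^2-Q(v,v)$. Its zeros form the self-dual locus studied in \cite{BGST}. The next statement also covers its positive critical values.

\begin{corollary}
On each connected component of the critical locus of the flux potential, the self-dual and anti-self-dual parts of $v$ are constant, and so is each norm $\|v^{p,q}\|$. If $h^{3,1}=1$, every critical point with positive potential is isolated.
\end{corollary}
\begin{proof}
The two parts are $\frac12(v\pm C_sv)$, so the first assertion follows from Theorem \ref{main-intro}. The potential is positive exactly when $v^{3,1}\neq0$. If $h^{3,1}=1$ and $\xi\neq0$, the map $\overline{\theta_\xi}\colon V^{3,1}\to V^{4,0}$ is an isomorphism. Hence $Y_\xi v\neq0$, and Corollary \ref{cor-isolated} applies.
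\end{proof}

\subsection{Theta functions and Arakelov Green functions}\label{S43}
Let $A$ be a complex abelian variety. Let $\mathcal L$ be an ample line bundle on $A$, with a Hermitian metric of translation-invariant curvature.

\begin{corollary}\label{cor-theta}
Let $\phi\colon S\to A$ be quasi-finite, and let $\sigma$ be a nowhere vanishing algebraic section of $\phi^*\mathcal L$. Then $\log\|\sigma\|$ has finitely many critical points.
\end{corollary}
\begin{proof}
After a translation we may assume that $\mathcal L$ is symmetric. Then $\mathcal L^{\otimes2}$ is the pullback of the Poincar\'e bundle under $(\mathrm{id},\lambda)\colon A\to A\times A^\vee$, where $\lambda$ is the polarization defined by $\mathcal L$. The section $\sigma^2$ lifts $(\phi,\lambda\circ\phi)$ to the Poincar\'e torsor, and so defines a $1$-motive over $S$ \cite[\S10]{Del3}. Its Hodge realization is a symmetric biextension. Its height is a nonzero multiple of $\log\|\sigma\|$ plus a constant \cite[\S3]{Hain}, and its Betti map is a local lift of $\phi$ to $H_1(A,\R)$.

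By Theorem \ref{height-intro}, the critical locus has finitely many connected components, and $\phi$ is constant on each. Since $\phi$ is quasi-finite, they are points.
\end{proof}

Let $X$ be a compact Riemann surface of genus $g\geq1$, with Arakelov form $\mu$. Let $G_p$ be the Green function for $\mu$ with pole at $p$. In genus one, Lin and Wang \cite{LW} proved that $G_p$ has three or five critical points. In higher genus we obtain finiteness, without a count.

\begin{corollary}
For every $X$ and every $p\in X$, the function $G_p$ has finitely many critical points.
\end{corollary}
\begin{proof}
Let $\phi$ embed $X$ in its Jacobian. A suitable translate $\mathcal L$ of the theta bundle satisfies $\phi^*\mathcal L\cong\mathcal O_X(gp)$, and the pulled-back metric has first Chern form $g\mu$. The canonical section $\sigma$ of $\mathcal O_X(gp)$ thus satisfies $\log\|\sigma\|=gG_p+\text{const}$. Apply Corollary \ref{cor-theta} to $S=X\setminus\{p\}$.
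\end{proof}

\end{document}
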